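# The Poisson boundary of linear groups, without discreteness or moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finitely generated Zariski-dense subgroup of a semisimple group over an arbitrary field. We show that one finite product of flag varieties is the Poisson boundary of every non-degenerate random walk of finite entropy on $\Gamma$. We also show that this boundary is generated by the Furstenberg boundaries of the Galois conjugates of $\Gamma$ over local fields. The same method determines the extent to which the Cuno–Sava-Huss description for Baumslag–Solitar groups survives without moment conditions.

## 1. Introduction

Call a probability measure $\mu$ on a countable group *admissible* if its support generates the group as a semigroup and its entropy $H(\mu)$ is finite.

Cuno and Sava-Huss [CS] identified the Poisson boundary of non-amenable Baumslag–Solitar groups under moment conditions. These groups act non-properly on a tree, and the part of the boundary that the tree misses is found in a second action, on the real line. Kaimanovich [K2] had seen a similar phenomenon for $\mathrm{BS}(1,2)$. This raises two general questions. Is the Poisson boundary of a non-discrete group obtained by combining the geometric boundaries of its different actions? Are moment conditions needed?

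Linear groups are the central case. The best previous results are the following.

* For **discrete** subgroups of semisimple Lie groups, the Poisson boundary is a flag variety. Ledrappier [L] and Kaimanovich [K1] proved this under a first moment, and Kaimanovich [K3] under finite entropy and a logarithmic moment. Chawla, Forghani, Frisch and Tiozzo [CFFT2] proved it for all admissible measures on Zariski-dense discrete subgroups, having earlier treated acylindrically hyperbolic groups [CFFT1].
* For matrices with **rational** entries and measures with a **finite first moment**, Brofferio and Schapira [BS] identified the boundary with a product of real and $p$-adic flag varieties. They note that their method adapts to number fields.

To our knowledge, no general identification was known for non-discrete groups with transcendental entries, even for simple random walk. Nor was one known without moment conditions for groups such as $\mathrm{SL}_3(\mathbb Z[1/2])$. We remove the restrictions on discreteness, on the field and on moments simultaneously.

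### Linear groups

Let $G\subset \mathrm{SL}_d$ be a simply connected Chevalley group, such as $\mathrm{SL}_d$ itself. Let $R$ be a finitely generated integral domain of any characteristic, with fraction field $K$, and let $\Gamma\le G(R)$ be Zariski dense in $G$.

A *place* $v$ of $K$ is one of the following:

* a *complex* place, given by an embedding of $K$ in $K_v=\mathbb C$;
* a *discrete* place, given by a discrete valuation, with completion $K_v$.

A place is *local* if $K_v$ is locally compact. Let $\kappa_v$ be the Cartan projection of $G(K_v)$, and let $\theta_v$ be the set of simple roots $\alpha$ for which $\alpha\circ\kappa_v$ is unbounded on $\Gamma$. Let $\mathcal F_v=G(K_v)/P_{\theta_v}(K_v)$ be the corresponding flag variety. For $\mathrm{SL}_d$, its flags contain an $i$-dimensional subspace exactly when the ratio of the $i$-th and $(i+1)$-th singular values is unbounded on $\Gamma$. Put $\mathcal F_S=\prod_{v\in S}\mathcal F_v$.

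Call a $\Gamma$-space a *universal model* if, for every admissible $\mu$, it carries a unique $\mu$-stationary probability measure and is, with that measure, the Poisson boundary of $(\Gamma,\mu)$.

**Theorem A.**

1. *There is a finite set $S$ of places such that $\mathcal F_S$ is a universal model.*
2. *There is a countable set $S'$ of local places such that the compact space $\mathcal F_{S'}$ is a universal model.*
3. *In (1), one may take any finite $S$ such that, for each $C$, only finitely many elements of $\Gamma$ have all entries bounded by $C$ at every $v\in S$. This part holds for every countable field $K$ and every Zariski-dense $\Gamma\le G(K)$.*

Part (3) with one complex place recovers the discrete case.

Theorem A identifies the boundary of **every finitely generated linear group $\Delta$ with no non-trivial unipotent normal subgroup**, and so of every irreducible one. Indeed, let $H$ be the identity component of the Zariski closure of $\Delta$ over an algebraically closed field. The map from $\Delta\cap H$ to the adjoint semisimple quotient of $H$ has central kernel. The preimage of its image in the simply connected cover is finitely generated, so it is a group $\Gamma$ as above. It is classical that the Poisson boundary is unchanged by central quotients and by passing to the first-return measure on a finite-index subgroup (see [F, K2]). Both operations preserve admissibility.

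Sometimes one place suffices, even though the hypothesis of (3) fails.

**Theorem B.** *Let $d\ge2$ and $m\ge1$. The variety of full flags over the completion of $\mathbb Q(t_1,\dots,t_m)$ at the total degree valuation is a universal model for $\mathrm{SL}_d(\mathbb Z[t_1,\dots,t_m])$. In particular, the Poisson boundary of $\mathrm{SL}_d(\mathbb Z[t])$ is the flag variety over $\mathbb Q((1/t))$.*

Write $h(\mu)=\lim H(\mu^{*n})/n$ for the asymptotic entropy.

**Corollary C.** *Let $\mu$ be admissible on $\Gamma\le G(R)$. If $\mu_i\to\mu$ pointwise and $H(\mu_i)\to H(\mu)$, then $h(\mu_i)\to h(\mu)$.*

Silva [Si] showed how such continuity follows from an identification of the boundary, and we follow his argument.

### Baumslag–Solitar groups

The group $\mathrm{BS}(p,q)=\langle a,b\mid ab^p=b^qa\rangle$ acts on its Bass–Serre tree $\mathcal T$. It acts on $\mathbb R$ by $a(x)=qx/p$ and $b(x)=x+1$. Write $g(x)=A_gx+B_g$, and let $Z_n$ be the random walk.

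**Theorem D.** *Let $|p|,|q|\ge2$ and let $\mu$ be admissible.*

1. *Unless $A_{Z_n}\to0$ almost surely, the Poisson boundary is $\partial\mathcal T$ with the hitting measure.*
2. *If $B_{Z_n}$ converges almost surely, it is $\partial\mathcal T\times\mathbb R$ with the hitting measure.*
3. *In the remaining case the description can fail. For $1<p<q$, there is an admissible $\mu$ for which no stationary measure on $\partial\mathcal T\times(\mathbb R\cup\{\infty\})$ gives the Poisson boundary.*

If $\mathbb E\log(1+|B_{Z_1}|)<\infty$, then (1) or (2) applies. Indeed, $A_{Z_n}\to0$ forces exponential decay [Ke], and $B_{Z_n}$ then converges by the root test. So Theorem D contains the main theorem of [CS], which assumes a first moment, and further moments of order $2$ and $2+\varepsilon$ in the centred case.

### Scope and sources

Finite entropy cannot be dropped from Theorem A [CF]. Some finiteness condition on $R$ is also necessary: $\overline{\mathbb F}_p$ has no places, but $\mathrm{SL}_2(\overline{\mathbb F}_p)$ has admissible measures with non-trivial boundary [FHTV]. We do not treat general linear groups with unipotent normal subgroups.

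The idea of revealing a small amount of extra information about the walk comes from [CFFT1, CFFT2]. The use of finitely many valuations to control a ring goes back to [AS, GHW]. We combine these with moment-free estimates for random matrices that need no local compactness and are uniform as the place varies.

## 2. A criterion for maximality

Let $(X_k)_{k\in\mathbb Z}$ be independent with law $\mu$, and let $\tau$ be the shift. Put $X_{j,k}=X_{j+1}\cdots X_k$ and $Z_n=X_{0,n}$.

A *boundary map* is a measurable function $\xi$ of $X_1,X_2,\dots$, with values in a standard Borel $\Gamma$-space, such that $\xi_k=\xi\circ\tau^k$ satisfies $\xi_{k-1}=X_k\xi_k$. Its target, with the law $\nu$ of $\xi$, is a quotient of the Poisson boundary. We call $\xi$ *maximal* if this quotient is the whole Poisson boundary.

We use Kaimanovich's theorem [K3, §4]. Let $H(\mu)<\infty$ and put $p_n^\xi(g)=\mathbb P(Z_n=g\mid\xi)$. Then almost surely
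$$-\tfrac1n\log p_n^\xi(Z_n)\to h(\mu)-h_\mu(\nu),\qquad h_\mu(\nu)=\sum_g\mu(g)\,\mathrm{KL}(g\nu\,\|\,\nu)=I(X_1;\xi).$$
The map $\xi$ is maximal if and only if this limit is zero.

Given an event $E$, call the time $k$ *marked* if $\tau^k\omega\in E$. Put $W_k=X_k$ if $k$ is marked, and $W_k=*$ otherwise. The word $(W_1,\dots,W_n)$ is the *transcript*.

**Lemma 1.** *Let $H(\mu)<\infty$. Suppose that for every small $\delta>0$ there are an event $E$ with $\mathbb P(E)<\delta$ and sets $L_n\subset\Gamma$, depending measurably on $\xi$ and the transcript, with the following property. With positive probability, there are infinitely many $n$ with $Z_n\in L_n$ and $|L_n|\le e^{\delta n}$. Then $\xi$ is maximal.*

*Proof.* Let $\phi(t)=-t\log t$. For $\delta<1/e$,
$$H(W_0)\le\psi(\delta):=\delta+\sum_g\phi(\min(\delta,\mu(g))).$$
By dominated convergence, $\psi(\delta)\to0$ as $\delta\to0$.

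Let $\pi$ be the law of $W_0$. By Birkhoff's theorem, almost surely $\prod_{k\le n}\pi(W_k)\ge e^{-n(\psi(\delta)+\delta)}$ for large $n$. At most $e^{n(\psi(\delta)+\delta)}$ words satisfy this inequality. Let $L_n'(\xi)$ be the union, over these words, of those sets $L_n$ that have at most $e^{\delta n}$ elements. With positive probability, $Z_n\in L_n'(\xi)$ infinitely often.

Suppose that $h'=h(\mu)-h_\mu(\nu)>0$. Then
$$\mathbb P\big(Z_n\in L_n'(\xi),\ p_n^\xi(Z_n)\le e^{-nh'/2}\big)\le e^{n(\psi(\delta)+2\delta-h'/2)},$$
which is summable for small $\delta$. Borel–Cantelli and Kaimanovich's theorem give a contradiction. ∎

**The marking we use.** Suppose that a stationary notion of *good time* is given, with $\mathbb P(0\text{ is good})>1-\delta/3$. Choose a finite $F_0\subset\Gamma$ with $\mu(F_0)>1-\delta/3$. Mark $k$ unless $X_k\in F_0$ and both $k-1$ and $k$ are good. Then $\mathbb P(E)<\delta$.

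If $n$ is good, cut $\{1,\dots,n\}$ into maximal runs of marked times and single unmarked times. This gives a factorisation
$$Z_n=Y_1\cdots Y_r,\qquad r\le n.\tag{1}$$
Every factor ends at a good time. Every factor either is determined by the transcript or belongs to $F_0$.

## 3. Random matrices at an arbitrary place

Replacing $\mu$ by $(\mu+\delta_e)/2$ changes neither harmonic functions nor stationary measures. So in §§3–6 we assume $\mu(e)>0$.

Let $V$ be an absolutely irreducible representation of $G$ over $K$, with $\dim V\ge2$ and with a fixed basis. At discrete places, give $V\otimes K_v$ the maximum norm in this basis. At complex places, use one fixed Hermitian norm. Duals, exterior squares and operators get the induced norms. Put
$$\operatorname{dist}(x,y)=\frac{\|x\wedge y\|}{\|x\|\|y\|},\qquad \gamma(g)=\frac{\|\wedge^2g\|}{\|g\|^2},\qquad D(g,x)=\log\frac{\|g\|\|x\|}{\|gx\|}\ge0 .$$
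Then $\operatorname{dist}$ is a complete separable metric on projective space, and
$$\operatorname{dist}(gx,gy)\le\gamma(g)\,e^{D(g,x)+D(g,y)}.\tag{2}$$

**Lemma 2.** *For each $\delta>0$ there are an integer $m$ and a finite set $F\subset\Gamma$ with the following property. At every place $v$ there is $\varepsilon=\varepsilon_v\in(0,1]$ such that $\|u\|\le\varepsilon^{-1}$ for $u\in F$, and*
$$\mathbb P\big(Z_m\in F,\ \|gZ_mh\|\ge\varepsilon\|g\|\|h\|\big)\ge1-\delta\tag{3}$$
*for every operator $g$ and every operator or vector $h$ over $K_v$.*

*One can take $\varepsilon_v=c_v/\max_{x\in Q}|x|_v$, where $Q\subset K$ is finite and independent of $v$. Here $c_v=1$ at discrete places, and $c_v$ is one fixed constant at complex places. The same $m$ and $F$ can be used for finitely many representations.*

*Proof.* Let $s_j(n)$ be the supremum of $\mathbb P(Z_n\in\mathcal E)$ over $K$-subspaces $\mathcal E\subset\operatorname{End}(V)$ of dimension at most $j$. It decreases in $n$ to a limit $s_j$, and $s_0=0$. We claim that $s_j=0$ for all $j<\dim\operatorname{End}(V)$.

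Otherwise, take the least $j$ with $s=s_j>0$, and an integer $l>1/s$. For a finite $\Sigma\subset\Gamma$, the subspaces having fewer than $l$ distinct translates $g^{-1}\mathcal E$, $g\in\Sigma$, form a Zariski-closed subset of a union of Grassmannians. By Noetherianity, some $\Sigma$ makes this set minimal. Then every subspace with infinite $\Gamma$-orbit has at least $l$ such translates. Choose $r$ with $\Sigma\subset\operatorname{supp}\mu^{*r}$.

Choose $\mathcal E_n$ of dimension at most $j$ with $\mathbb P(Z_{n+r}\in\mathcal E_n)\to s$. For large $n$, the orbit of $\mathcal E_n$ is infinite. Indeed, a finite-index subgroup of $\Gamma$ is Zariski dense, so it spans $\operatorname{End}(V)$ by Burnside's theorem. A finite orbit would therefore make $\mathcal E_n$ a proper left ideal containing an invertible element.

Now
$$\mathbb P(Z_{n+r}\in\mathcal E_n)=\sum_g\mu^{*r}(g)\,\mathbb P(Z_n\in g^{-1}\mathcal E_n),$$
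and each probability on the right is at most $s+o(1)$. Hence $\mathbb P(Z_n\in g^{-1}\mathcal E_n)\to s$ for each $g\in\Sigma$. Distinct translates meet in dimension less than $j$, so their intersections have probability $o(1)$. Thus $ls\le1$, a contradiction. This proves the claim.

Choose $m$ with $s_j(m)<\delta/2$ for all $j<\dim\operatorname{End}(V)$, and choose $F$ with $\mu^{*m}(F)>1-\delta/2$. Let $Q$ consist of $1$, the matrix entries of the elements of $F$, and the coefficients that express the matrix units in each basis of $\operatorname{End}(V)$ drawn from $F$.

Given $g$ and $h$, some matrix unit $E_{ab}$ satisfies $\|gE_{ab}h\|\ge c\|g\|\|h\|$. Here $c=1$ at discrete places, and $c$ is a fixed constant at complex places. So, for suitable $c_v$, every basis drawn from $F$ contains an element $u$ with $\|guh\|\ge\varepsilon\|g\|\|h\|$. The elements of $F$ that violate this inequality therefore span a proper subspace, and (3) follows. ∎

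For $n\ge m$ and $x\neq0$, apply (3) with $h=X_{m,n}x$. This gives
$$\mathbb P\big(\|gZ_nx\|\ge\varepsilon^2\|g\|\|Z_nx\|\big)\ge1-\delta.\tag{4}$$

Over local fields, the qualitative content of the next proposition is classical [GR, BQ]. For $\mathrm{SL}_2$ over general valued fields, see [DF].

**Proposition 3.** *Suppose that $\inf_\Gamma\gamma=0$ at $v$.*

*(a) There is a boundary map $\xi$ into the projective space of $V\otimes K_v$ such that $Z_nx\to\xi$ in probability for every $x$. More precisely, for $\delta>0$ and $w\in\Gamma$ there is $n_0$, independent of $v$ and $x$, such that*
$$\mathbb P\big(\operatorname{dist}(Z_nx,\xi)>\varepsilon^{-12}\gamma(w)\big)\le5\delta\qquad(n\ge n_0).\tag{5}$$

*(b) Almost surely, $\sup_{j<0}D(X_{j,0},\xi)<\infty$.*

*Proof.* (a) Choose $l$ with $\mu^{*l}(w)>0$. Divide time into blocks, each made of three parts of lengths $m,l,m$. Choose $n_1$ so that, with probability at least $1-\delta$, some block before time $n_1$ has middle product $w$.

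Condition on all the middle parts and take the first such block. Then $Z_{n_1}=guwu'g'$, where, given $g$ and $g'$, the elements $u,u'$ are independent with law $\mu^{*m}$. Apply (3) twice. With probability at least $1-2\delta$, we have $u,u'\in F$ and $\|Z_{n_1}\|\ge\varepsilon^2\|g\|\|w\|\|g'\|$. In that case also
$$\|\wedge^2Z_{n_1}\|\le\varepsilon^{-4}\|g\|^2\|\wedge^2w\|\|g'\|^2 .$$
So $\gamma(Z_{n_1})\le\varepsilon^{-8}\gamma(w)$ with probability at least $1-3\delta$.

Let $n,n'\ge n_0:=n_1+m$. Apply (4) to the increments after time $n_1$, with $g=Z_{n_1}$, and use (2). For all $x,x'$ we get
$$\mathbb P\big(\operatorname{dist}(Z_nx,Z_{n'}x')>\varepsilon^{-12}\gamma(w)\big)\le5\delta .$$
The number $\varepsilon$ does not depend on $w$, and $\gamma(w)$ can be arbitrarily small. So $Z_nx$ is Cauchy in probability, and its limit $\xi$ does not depend on $x$. The limit is a boundary map and satisfies (5).

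(b) Passing to the limit in (4) gives, for every operator $g$,
$$\mathbb P\big(\|g\xi\|\ge\varepsilon^2\|g\|\|\xi\|\big)\ge1-\delta.\tag{6}$$
Taking $g$ of rank one shows that $\xi$ almost surely avoids any given hyperplane.

Transposition preserves norms and $\gamma$. So (a) applies to the dual representation and the reflected walk. It gives random linear forms $f_j$, defined up to scalars and depending only on $(X_k)_{k\le j}$, such that $f_0$ is proportional to $f_jX_{j,0}$. By independence, $f_0(\xi)\ne0$ almost surely.

Fix $c>0$. Let $\Omega_c=\{|f_0(\xi)|\ge c\|f_0\|\|\xi\|\}$ and $\mathcal G_j=\sigma(X_k:k>j)$. By Lévy's zero–one law, almost surely on $\Omega_c$ we have $\mathbb P(\Omega_c\mid\mathcal G_j)>1/2$ for all sufficiently negative $j$. The form $f_j$ is independent of $\mathcal G_j$. So the dual version of (6) gives a constant $c_0>0$ with
$$\mathbb P\big(\|f_jX_{j,0}\|\ge c_0\|f_j\|\|X_{j,0}\|\ \big|\ \mathcal G_j\big)\ge\tfrac12 .$$
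When this event and $\Omega_c$ both occur,
$$\|X_{j,0}\xi\|\ge\frac{|f_j(X_{j,0}\xi)|}{\|f_j\|}\ge cc_0\|X_{j,0}\|\|\xi\|.$$
The inequality between the outer terms is $\mathcal G_j$-measurable. It therefore holds almost surely whenever $\mathbb P(\Omega_c\mid\mathcal G_j)>1/2$. This proves (b) on $\Omega_c$. Let $c\to0$. ∎

## 4. A flag and a Cartan projection locate an element

We recall some structure theory [St]. Let $T$ be a split maximal torus and $TN$ a Borel subgroup. Let $\Pi$ be the set of simple roots, and $\omega_\alpha$ the fundamental weights. At a discrete place, let $U=G(\mathcal O_v)$. At a complex place, let $U$ be the standard maximal compact subgroup. Then
$$G(K_v)=T(K_v)N(K_v)U=UT^+U,\qquad T^+=\{t:|\alpha(t)|\ge1\text{ for all }\alpha\in\Pi\}.$$
Define the vector $\log|t|$ by $\chi(\log|t|)=\log|\chi(t)|$ for all characters $\chi$. Then $\kappa_v(utu')=\log|t|$ for $t\in T^+$ and $u,u'\in U$.

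Let $V_\alpha$ be the irreducible representation of highest weight $\omega_\alpha$. We use a weight basis of an admissible lattice (in characteristic $p$, a weight basis over $\mathbb F_p$), and a $U$-invariant Hermitian norm. All the norms of §3 are then $U$-invariant. Let $e_\alpha$ be a unit highest weight vector and $e_\alpha^*$ the corresponding coordinate form. The weight $\omega_\alpha-\alpha$ dominates every weight of $V_\alpha$ other than $\omega_\alpha$. Hence, in $V_\alpha$,
$$\log\|g\|_{v,\alpha}=\omega_\alpha(\kappa_v(g)),\qquad\gamma_{v,\alpha}(g)=e^{-\alpha(\kappa_v(g))}.$$
So Proposition 3 applies to $V_\alpha$ exactly when $\alpha\in\theta_v$.

We identify $\mathcal F_v$ with the orbit of $([e_\alpha])_{\alpha\in\theta_v}$ in the product of the projective spaces. The orbit map of $G/P_{\theta_v}$ is a closed immersion in characteristic zero, and is finite and purely inseparable onto its image in characteristic $p$. In both cases it is a homeomorphism onto a closed set on $K_v$-points.

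Proposition 3 thus gives a boundary map $\xi^v$ into $\mathcal F_v$. For a countable set $S$ of places, put $\xi^S=(\xi^v)_{v\in S}$. Then $Z_n\eta\to\xi^S$ in probability for every $\eta\in\mathcal F_S$. Consequently **the law of $\xi^S$ is the unique stationary measure on $\mathcal F_S$**. Only maximality remains to be proved.

Say that $g$ is *$C$-aligned* with $\eta\in\mathcal F_v$ if $D_{v,\alpha}(g,g^{-1}\eta_\alpha)\le C$ for all $\alpha\in\theta_v$.

**Lemma 4.** *For every $v$ and $C$ there is $C'$ with the following property. Suppose that $g,g'\in\Gamma$ are $C$-aligned with the same $\eta\in\mathcal F_v$, and that $\big|\log\|g\|_{v,\alpha}-\log\|g'\|_{v,\alpha}\big|\le1$ for all $\alpha\in\theta_v$. Then the entries of $g^{-1}g'$ are bounded by $C'$ at $v$.*

*Proof.* We drop the index $v$. All bounds below depend only on $\Gamma$, $v$ and $C$.

Write $\eta=uP_\theta$ with $u\in U$. Write $g=utyu_1$ with $t\in T(K_v)$, $y\in N(K_v)$ and $u_1\in U$. Put $z=\kappa(g)-\log|t|$.

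For $\alpha\in\theta$, the line $g^{-1}\eta_\alpha$ is spanned by $u_1^{-1}e_\alpha$, which $g$ maps to $\omega_\alpha(t)ue_\alpha$. So alignment says that $0\le\omega_\alpha(z)\le C$ for $\alpha\in\theta$.

*The vector $z$ is bounded.* Let $W'$ be generated by the reflections in the roots of $\Pi\setminus\theta$. Let $\beta\in\Pi$ and $s\in W'$. The scalar $(s\omega_\beta)(t)$ is an eigenvalue of $ty$ on $V_\beta$, so $(s\omega_\beta)(\log|t|)\le\omega_\beta(\kappa(g))$. Therefore
$$(s\omega_\beta)(z)\ge(s\omega_\beta-\omega_\beta)(\kappa(g))\ge-O(1).$$
The last step holds because $s\omega_\beta-\omega_\beta$ is a combination of roots in $\Pi\setminus\theta$, and these are bounded on $\kappa(\Gamma)$.

The sum $\sum_{s\in W'}s\omega_\beta$ is $W'$-invariant, so it is a combination of the $\omega_\alpha$ with $\alpha\in\theta$. Its value at $z$ is therefore bounded. Each summand is bounded below, so each is bounded. In particular $\omega_\beta(z)=O(1)$ for every $\beta$.

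*The element $y$ is bounded.* Since $e_\beta^*\circ ty=\omega_\beta(t)\,e_\beta^*\circ y$, we have
$$\|e_\beta^*\circ y\|\le e^{\omega_\beta(z)}=O(1)\qquad(\beta\in\Pi).\tag{7}$$
The map $y\mapsto(e_\beta^*\circ y)_\beta$ is an orbit map of the unipotent group $N$, so its image is Zariski closed, by the Kostant–Rosenlicht theorem. It is injective on geometric points, because the common stabiliser of the lines $[e_\beta^*]$ is the opposite Borel subgroup. Hence it is a finite morphism. The entries of $y$ thus satisfy fixed monic equations whose coefficients are polynomials in the coordinates of the $e_\beta^*\circ y$. By (7), they are bounded.

In the same way $g'=ut'y'u_1'$, with the same $u$. The linear forms $\omega_\alpha$ ($\alpha\in\theta$) and $\alpha$ ($\alpha\notin\theta$) form a basis, so $\kappa(g)-\kappa(g')=O(1)$. Hence $t^{-1}t'$ is bounded, and so is $g^{-1}g'=u_1^{-1}y^{-1}t^{-1}t'y'u_1'$. ∎

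## 5. Choosing the places

Say that places $v_i$ *converge* to a discrete place $v$ if
$$|x|_{v_i}^{\lambda_i}\to|x|_v\qquad\text{for all }x\in K.$$
Here either all $v_i$ are complex and $1\ge\lambda_i\to0$, or all are discrete, suitably normalised, and $\lambda_i=1$.

The finiteness statements in the next lemma are in the spirit of [AS, GHW].

**Lemma 5.** *(a) There is a finite set $S_0$ of discrete places, each a limit of local places, such that for every $C$ the additive group*
$$M_C=\{x\in R:|x|_v\le C\text{ for all }v\in S_0\}$$
*is finitely generated.*

*(b) For every finitely generated additive subgroup $M\subset K$, there is a finite set $S_1$ of complex places such that every subset of $M$ bounded at all $v\in S_1$ is finite.*

*Proof.* Write $K$ as a finite separable extension, of degree $r$, of the fraction field $K_0$ of $A$, where $A=\mathbb Z[t_1,\dots,t_m]$ or $\mathbb F_p[t_1,\dots,t_m]$. Fix a basis $(b_j)$ of $K/K_0$, with trace-dual basis $(b_j^*)$. Clear the denominators of the structure constants and of the coordinates of $1$ and of generators of $R$. This gives $0\neq f\in A$ with $R\subset\bigoplus_jA[1/f]\,b_j$.

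(a) On $K_0$, consider the absolute value $e^{\deg}$ (if $m\ge1$) and the absolute values $e^{-\operatorname{ord}_\pi}$, for the prime factors $\pi$ of $f$. A subset of $A[1/f]$ that is bounded for all of these lies in
$$f^{-l}\{\text{elements of $A$ of degree}\le l'\}$$
for some $l,l'$. This is a finitely generated group.

Each of these absolute values $|\cdot|_0$ is a pointwise limit of $|\sigma_i(\cdot)|^{\lambda_i}$, for embeddings $\sigma_i$ of $K_0$ in local fields. There are three cases.

* *The degree.* Use $\mathbb C$ with $z=2$, or $\mathbb F_p((1/z))$. Choose a tuple $a$ algebraically independent over the subfield generated by $z$. Send $t$ to $z^ia$, and put $\lambda_i=1/\log|z^i|$.
* *A non-constant $\pi$.* Embed the fraction field of $A/\pi$ in a local field, taking $\mathbb C$ in characteristic zero. Let $a$ be the image of $t$. Send $t$ to algebraically independent tuples $a_i\to a$, and put $\lambda_i=-1/\log|\pi(a_i)|$. Polynomials prime to $\pi$ do not vanish at $a$, so the limit is as required.
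* *A prime number $\pi=p$.* Choose a point over a finite field at which the first $i$ non-zero polynomials over $\mathbb F_p$ do not vanish. Send $t$ to an algebraically independent integral lift of this point in a $p$-adic field, normalised by $|p|=e^{-1}$.

Each $\sigma_i$ has $r$ extensions $\sigma_{ij}$ to $K$, each with values in a local field. Every $x\in K$ satisfies a monic equation over $K_0$, so $|\sigma_{ij}(x)|^{\lambda_i}$ is bounded in $i$. Along a diagonal subsequence, these functions converge for each $j$. The limit $|\cdot|_j$ is multiplicative and extends $|\cdot|_0$. It is ultrametric, since $\lambda_i\to0$ in the complex case. As $K/K_0$ is finite, it is a discrete place. Moreover
$$|\operatorname{Tr}_{K/K_0}x|_0=\lim_i\Big|\sum_j\sigma_{ij}(x)\Big|^{\lambda_i}\le\max_j|x|_j .$$
Let $S_0$ consist of all these limits. The coordinates $\operatorname{Tr}(xb_j^*)$ of the elements $x\in M_C$ are then bounded for each $|\cdot|_0$. So $M_C$ is finitely generated.

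(b) In positive characteristic $M$ is finite, and we take $S_1=\emptyset$. In characteristic zero, let $(x_i)$ be a $\mathbb Z$-basis of $M$, with coordinates $x_{ij}\in\mathbb Q(t)$.

Suppose that $c_i\in\mathbb C$ and that $\sum_ic_i\sigma(x_i)=0$ for every embedding $\sigma:K\to\mathbb C$. Multiply by $\sigma(b_j^*)$ and sum over the extensions of a given embedding of $K_0$. This shows that $\sum_ic_ix_{ij}$ vanishes at every algebraically independent tuple, so it is zero in $\mathbb C(t)$. Since $\mathbb Q(t)$ and $\mathbb C$ are linearly disjoint over $\mathbb Q$, all $c_i$ vanish.

Hence finitely many embeddings give an injective linear map $M\otimes\mathbb C\to\mathbb C^{S_1}$. The image of $M$ is then discrete. ∎

## 6. Proofs of the results on linear groups

For a finite set $S$ of places, the *profile* of $g$ is the integer vector $(\lfloor\log\|g\|_{v,\alpha}\rfloor)_{v\in S,\,\alpha\in\theta_v}$.

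**Proposition 6.** *Let $S$ be finite and $\xi=\xi^S$. Suppose that there are sets $\Lambda(\eta)\subset\Gamma$, depending measurably on $\eta\in\mathcal F_S$, such that:*

*(i) $\liminf_n\mathbb P(Z_n\in\Lambda(\xi))>0$;*

*(ii) for every $C$, the number of $g\in\Lambda(\eta)$ that have a given profile and are $C$-aligned with $\eta$ at all $v\in S$ is bounded, uniformly in $\eta$ and the profile.*

*Then $\xi$ is maximal.*

*Proof.* Let $\delta>0$ be smaller than the liminf in (i). Call $k$ good if
$$D_{v,\alpha}(X_{j,k},\xi_k)\le C\qquad\text{for all }j<k,\ v\in S,\ \alpha\in\theta_v .$$
By Proposition 3(b), we can choose $C$ so that this has probability greater than $1-\delta/3$. Use the marking of §2.

Let $n$ be good, and let $k_i$ be the time at which the factor $Y_i$ in (1) ends. For each $v\in S$ and $\alpha\in\theta_v$,
$$\prod_i\|Y_i\|\ \ge\ \|Z_n\|\ \ge\ \frac{\|Z_n\xi_n\|}{\|\xi_n\|}=\prod_i\frac{\|Y_i\xi_{k_i}\|}{\|\xi_{k_i}\|}\ \ge\ e^{-Cn}\prod_i\|Y_i\|.$$
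The factors not determined by the transcript lie in the finite set $F_0$. So the transcript determines an interval of length $O(n)$ that contains $\log\|Z_n\|_{v,\alpha}$. Only polynomially many profiles are compatible with these intervals.

Let $L_n$ consist of the elements of $\Lambda(\xi)$ that have one of these profiles and are $C$-aligned with $\xi$ at all $v\in S$. By (ii), $|L_n|$ grows at most polynomially. We have $Z_n\in L_n$ whenever $n$ is good and $Z_n\in\Lambda(\xi)$. The probability of this event is bounded below for large $n$, so with positive probability it occurs infinitely often. Apply Lemma 1. ∎

### Proof of Theorem A(3)

Take $\Lambda(\eta)=\Gamma$. Lemma 4 gives (ii). Sections 2–4 did not use the ring $R$. ∎

### Proof of Theorem A(1)

Take $S_0$ from Lemma 5. The complex places we need depend on the alignment constant at $S_0$. We therefore first fix that constant independently of $\mu$, by a finite-set argument like that of [AMS].

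Apply Lemma 2 to one fixed admissible measure, with $\delta$ small enough for a union bound over all pairs $(v,\alpha)$ with $v\in S_0$. This gives a finite set $F_1\subset\Gamma$ and a constant $C_1$, depending only on $\Gamma$ and $S_0$, with the following property:

> (∗) For every $g\in\Gamma$ and $\eta\in\mathcal F_{S_0}$, there is $u\in F_1$ such that $gu$ is $C_1$-aligned with $gu\eta$ at every $v\in S_0$.

Indeed, (3) provides $u$ with $\|gu\eta_\alpha\|\ge\varepsilon\|g\|\|\eta_\alpha\|\ge\varepsilon^2\|gu\|\|\eta_\alpha\|$ for all these pairs.

Let $C_1'$ be the largest constant that Lemma 4 gives for $C_1$ and $v\in S_0$. Apply Lemma 5(b) to $M=M_{C_1'}$ to obtain $S_1$. Put $S=S_0\cup S_1$. This set does not depend on $\mu$.

Now let $\mu$ be admissible. Let $\Lambda(\eta)$ consist of the elements that are $C_1$-aligned with $\eta$ at every $v\in S_0$.

To check (i), choose $l$ and $c>0$ with $\mu^{*l}\ge c$ on $F_1$. The product $X_{n-l,n}$ is independent of $(Z_{n-l},\xi_n)$. So (∗) gives, for $n\ge l$,
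$$\mathbb P\big(Z_n\in\Lambda(\xi)\mid Z_{n-l},\xi_n\big)\ge c.\tag{8}$$

To check (ii), let $g,g'\in\Lambda(\eta)$ have the same profile and be $C$-aligned with $\eta$ at all $v\in S$. By Lemma 4 at $S_0$, the entries of $g^{-1}g'$ lie in $M$. By Lemma 4 at $S_1$, they are bounded there in terms of $C$. So they lie in a finite set depending only on $C$. Proposition 6 applies. ∎

### Proof of Theorem A(2)

For each $v\in S_0$, choose local places $v_i\to v$. Let $S'$ consist of $S_1$ and all these $v_i$. It suffices to show that each component $\xi^v_\alpha$, for $v\in S_0$ and $\alpha\in\theta_v$, is a measurable function of $\xi^{S'}$. Then $\xi^{S'}$ determines the maximal boundary map $\xi^S$.

Work in $V_\alpha$, and use the index $i$ for the place $v_i$. Fixed multiplicative constants at complex places disappear when raised to the power $\lambda_i\to0$. So for $w\in\Gamma$, for non-zero vectors $x,y$ over $K$, and for each fixed $\delta$ in Lemma 2,
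$$\gamma_i(w)^{\lambda_i}\to\gamma_v(w),\qquad\varepsilon_i^{\lambda_i}\to\varepsilon_v,\qquad\operatorname{dist}_i(x,y)^{\lambda_i}\to\operatorname{dist}_v(x,y).\tag{9}$$

We first check that $\alpha\in\theta_{v_i}$ for large $i$. Take $\delta=1/2$ and choose $w$ with $\varepsilon_v^{-4}\gamma_v(w)<1$. By (9), the same inequality holds at $v_i$ for large $i$. By (3), some $u\in F$ satisfies $\|wuw\|_i\ge\varepsilon_i\|w\|_i^2$. Then
$$\varepsilon_i^{-4}\gamma_i(wuw)\le\big(\varepsilon_i^{-4}\gamma_i(w)\big)^2 .$$
Iterating gives $\inf_\Gamma\gamma_i=0$, as required.

Now fix $x,y$ over $K$. Let $\delta$ and $w$ be arbitrary, and take $n=n_0$ as in (5). Recall that $n_0$ does not depend on the place. Since $\operatorname{dist}_i^{\lambda_i}$ is a metric, with probability at least $1-10\delta$ we have
$$\begin{aligned}\big|\operatorname{dist}_i(y,\xi^{v_i}_\alpha)^{\lambda_i}-\operatorname{dist}_v(y,\xi^v_\alpha)\big|\le{}&\big(\varepsilon_i^{-12}\gamma_i(w)\big)^{\lambda_i}+\varepsilon_v^{-12}\gamma_v(w)\\&+\big|\operatorname{dist}_i(y,Z_nx)^{\lambda_i}-\operatorname{dist}_v(y,Z_nx)\big| .\end{aligned}$$
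By (9), the right side tends to $2\varepsilon_v^{-12}\gamma_v(w)$ as $i\to\infty$. For each $\delta$, this limit can be made arbitrarily small by the choice of $w$. Therefore
$$\operatorname{dist}_i(y,\xi^{v_i}_\alpha)^{\lambda_i}\to\operatorname{dist}_v(y,\xi^v_\alpha)\quad\text{in probability.}$$
The points $y$ defined over $K$ form a countable dense subset of projective space over $K_v$. So these distances determine $\xi^v_\alpha$. ∎

### Proof of Theorem B

Let $|\cdot|_v=e^{\deg}$ and $t=t_1$. Then $\Gamma\cap U=\mathrm{SL}_d(\mathbb Z)$. For $i\le d/2$, block-diagonal matrices with $i$ blocks $\left(\begin{smallmatrix}1&t^l\\0&1\end{smallmatrix}\right)$ have unbounded singular value gaps at positions $i$ and $d-i$. So $\theta_v=\Pi$.

Apply Lemma 2 to the Zariski-dense subgroup $\mathrm{SL}_d(\mathbb Z)$. Its proof gives $Q\subset\mathbb Q$, so $\varepsilon_v=1$. Thus (∗) holds with $C_1=0$ and $F_1\subset\mathrm{SL}_d(\mathbb Z)$.

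Suppose that $g,g'$ are $0$-aligned with $\eta$ and have the same profile. The logarithms of norms are integers, so $\kappa(g)=\kappa(g')$. In the proof of Lemma 4 we then have $z=0$. The entries of $y$ are among the minors bounded by (7), so $y\in U$. The same holds for $g'$. Hence
$$g^{-1}g'\in\mathrm{SL}_d(\mathbb Z).\tag{10}$$

Let $w=\prod_{i\ne j}(I+t^{n_{ij}}E_{ij})$, where the $n_{ij}$ are distinct powers of $2$. Define
$$\Lambda(\eta)=\{g:\ g\text{ is $0$-aligned with }\eta,\ \text{and }w\text{ is $0$-aligned with }g^{-1}\eta\}.$$

Let $\mathcal Y$ be the set of flags with which $w$ is $0$-aligned. Since $F_1\subset U$, property (∗) shows that the translates $(wu)^{-1}\mathcal Y$, $u\in F_1$, cover $\mathcal F_v$. The stationary measure is quasi-invariant, so $\mathbb P(\xi_n\in\mathcal Y)$ is a positive constant. Given $\xi_n$, the element $Z_n$ is $0$-aligned with $\xi$ with probability at least $c$, as in (8). This proves (i).

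If $g\in\Lambda(\eta)$, then $gw$ is $0$-aligned with $\eta$, and $\|gw\|_\alpha=\|g\|_\alpha\|w\|_\alpha$ for all $\alpha$. Let $g,g'\in\Lambda(\eta)$ have the same profile, and put $h=g^{-1}g'$. Applying (10) twice shows that $h$ and $w^{-1}hw$ are both constant matrices. Setting $t=0$ shows that they are equal. So $h$ commutes with every coefficient of $w$, including each $E_{ij}$ with $i\neq j$. Hence $h=\pm I$, which proves (ii). ∎

### Proof of Corollary C

Choose $\mu_i$-stationary measures $\nu_i$ on the compact space $\mathcal F_{S'}$. Every limit point of $(\nu_i)$ is $\mu$-stationary. By uniqueness, $\nu_i\to\nu$ weakly.

We have $h(\mu_i)\ge h_{\mu_i}(\nu_i)$ by [KV], and relative entropy is jointly lower semicontinuous. Fatou's lemma gives
$$\liminf_i h(\mu_i)\ge h_\mu(\nu)=h(\mu).$$
The inequality $\limsup_ih(\mu_i)\le h(\mu)$ holds on every countable group under our hypotheses [AAV]. ∎

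## 7. Proof of Theorem D

Let $o\in\mathcal T$ be the vertex with stabiliser $\langle b\rangle$. Without any moment condition, $Z_no$ converges almost surely to an end $\xi$. Its law $\nu$ is non-atomic and is the unique stationary measure on $\partial\mathcal T$; see [CaS] and [CS, §§4.2–4.3 and Appendix]. The reflected walk likewise gives ends $\xi_k^-=\lim_{j\to-\infty}X_{j,k}^{-1}o$. Almost surely $\xi_0^-\ne\xi$. Let $\ell$ be the line joining these two ends.

### Locating the vertex $Z_no$

Fix $\delta>0$. Call $k$ good if $o$ is within distance $C$ of the line $(\xi_k^-,\xi_k)$. For $k\ge0$, this means that $Z_ko$ is within $C$ of $\ell$. The measure $\nu$ is non-atomic and $\partial\mathcal T$ is compact. So for large $C$,
$$\mathbb P\big(k\text{ is good}\mid X_j,\ j\le k\big)>1-\delta/3.\tag{11}$$
Use the marking of §2. Almost surely, for large $n$, at most $\delta n$ times in $[1,n]$ are marked.

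Let $n$ be large and good. Project to $\ell$ the positions of the walk at the ends of the factors in (1). This gives
$$d_{\mathcal T}(o,Z_no)=\Big|\sum_i\pm\, d_{\mathcal T}(o,Y_io)\Big|+O(n)$$
for some choice of signs. The unmarked factors contribute $O(n)$. So the transcript leaves $O(n)2^{\delta n}$ possible values for this distance.

For large good $n$, the vertex $Z_no$ is also within $C$ of the ray $[o,\xi)$. Since $\mathcal T$ is locally finite, **$\xi$ and the transcript confine $Z_no$ to a set of $O(n)2^{\delta n}$ vertices**.

For each vertex, fix an element $g$ taking $o$ to it. If $Z_no=go$, then $Z_n=gb^j$ for some $j\in\mathbb Z$, and
$$A_{Z_n}=A_g,\qquad B_{Z_n}=B_g+jA_g.\tag{12}$$
It remains to locate $j$.

### Part (2)

The limit $\rho=\lim B_{Z_n}$ is a boundary map, so $\rho=B_{Z_n}+A_{Z_n}\rho_n$. For large $C'$, the ergodic theorem gives infinitely many good $n$ with $|\rho_n|\le C'$. At these times, (12) leaves at most $2C'+1$ values of $j$, given $\rho$ and $g$. Apply Lemma 1 to $(\xi,\rho)$.

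### Part (1)

The real random walk $\log|A_{Z_n}|$ does not tend to $-\infty$. It therefore almost surely has infinitely many weak ladder times, that is, times $n$ with $|A_{Z_n}|\ge|A_{Z_k}|$ for all $0\le k\le n$. The successive ladder times are stopping times. By (11), each is good with probability greater than $1-\delta/3$. So with positive probability infinitely many are good.

Choose $\delta_1>0$ so small that $\binom{n+r}{r}^{|F_0|}\le e^{\delta n/4}$ whenever $r\le\delta_1n$. Choose a finite set $F\supset F_0$ with $\mu(F)>1-\delta_1$. For large $n$, the number $r$ of times $k\le n$ with $X_k\notin F$ is at most $\delta_1n$. All these times are marked.

At such a time $k$, the slope $A_{Z_{k-1}}$ is determined by the transcript and the number of earlier unmarked occurrences of each element of $F_0$. For each element of $F_0$, these counts form a non-decreasing sequence of $r$ integers in $[0,n]$. So the transcript leaves at most $e^{\delta n/4}$ possibilities for the first sum in
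$$B_{Z_n}=\sum_{k\le n,\ X_k\notin F}A_{Z_{k-1}}B_{X_k}+\sum_{k\le n,\ X_k\in F}A_{Z_{k-1}}B_{X_k}.$$
At a ladder time, the second sum is $O(n|A_{Z_n}|)$. By (12), each choice of $g$ and of the first sum leaves $O(n)$ values of $j$.

At large good ladder times, $Z_n$ therefore lies in a list of size $O(n^2)\,2^{\delta n}e^{\delta n/4}\le e^{\delta n}$. Apply Lemma 1.

### Part (3)

Take independent random variables as follows:

* $J$ and $J'$ are uniform on $\{0,\dots,pq-1\}$;
* $\iota$ equals $1$ with a small probability $s>0$, and $-1$ otherwise;
* $M$ has full support on $\mathbb Z$, finite entropy, and $\mathbb E\log(1+|M|)=\infty$.

The law $\mu$ of $X=b^{J+M}a^\iota b^{J'}$ is admissible.

We have $-\infty<\mathbb E\log A_X<0$ and $\mathbb E\log^+|B_X|=\infty$. Under these conditions there is no stationary probability measure on $\mathbb R$ [V, Theorem 1.6]. So the only stationary measure on $\partial\mathcal T\times(\mathbb R\cup\{\infty\})$ is $\nu\otimes\delta_\infty$. It remains to show that $h_\mu(\nu)<h(\mu)$ for small $s$.

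Each vertex of $\mathcal T$ has $q$ upper and $p$ lower neighbours. Because $J$ is uniform, $Z_no$ is a Markov chain. It moves to a uniform upper neighbour with probability $s$, and to a uniform lower neighbour otherwise. Hence $\nu$ is $b$-invariant, and the conditional law $X_1\nu$ of $\xi$ depends only on $X_1o$. Thus
$$h_\mu(\nu)=I(X_1;\xi)\le H(X_1o),$$
and the right side tends to $\log p$ as $s\to0$.

Because $J'$ is uniform, the reflected walk projects to the same chain with $s$ and $1-s$ exchanged. With probability tending to one, its first $n$ steps include at most $2sn$ downward steps. Each such path has probability at most $q^{-(1-2s)n}$.

Removing backtracks turns such a path into the geodesic to its endpoint, and deletes at most $4sn$ steps. So at most $\sum_{j\le4sn}\binom nj(p+q)^j$ such paths have a given endpoint. Since $H(Z_n)\ge H(Z_n^{-1}o)$, it follows that
$$\liminf_{s\to0}h(\mu)\ge\log q>\log p .$$
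This completes the proof. ∎
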